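\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Da}{\mathrm{Diff}_{\mathrm{alg}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\im}{Im}

\title{Rational real algebraic varieties without\\ algebraic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
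A topological surface has at most one rational real algebraic model, and the algebraic diffeomorphisms of that model are dense among all diffeomorphisms. We prove that in every dimension greater than~$2$ there is a manifold with continuum many rational models, none of which has any algebraic diffeomorphism other than the identity. Every finite group is the full group of algebraic diffeomorphisms of some rational variety. We also prove that the $n$-torus and $S^2\times S^{n-2}$ have continuum many rational models for all $n\geq3$.
\end{abstract}
\begin{quote}\small
\textit{MSC 2020:} 14P25, 14E07, 14E05 \hfill\break
\textit{Keywords:} Rational model, algebraic diffeomorphism, Del Pezzo fibration, birational rigidity, weak positivity, delta invariant
\end{quote}

\section{Introduction}

A \emph{rational model} of a compact connected manifold~$N$ is a smooth projective real variety~$X$, birational over~$\R$ to a projective space, such that $X(\R)$ is diffeomorphic to~$N$. An \emph{algebraic diffeomorphism} $X(\R)\to Y(\R)$ is a birational map $X\dasharrow Y$ which, together with its inverse, is defined at all real points. Two models are \emph{isomorphic} if there is an algebraic diffeomorphism between them. We write $\Da(X(\R))$ for the group of algebraic diffeomorphisms of $X(\R)$ onto itself.

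For surfaces the picture is complete. Biswas and Huisman proved that two rational models of the same surface are isomorphic, and conjectured that $\Da(X(\R))$ is $n$-transitive for every~$n$~\cite{BH}. Huisman and Mangolte proved this conjecture~\cite{HM}. Koll\'ar and Mangolte then showed that $\Da(X(\R))$ is dense in the group of all diffeomorphisms~\cite{KM}. They pointed to results of Lukacki\u{\i} in the same direction for the standard spheres and tori of any dimension, and left open what happens for the other varieties birational to~$\P^n$.

The group of birational self-maps of such a variety is the whole Cremona group, and one might expect many of its elements to be defined at all real points. We show that it can happen that only the identity is. Let $\overline M_{0,5}$ be the moduli space of stable rational curves with five marked points. Its set of real points is the $5$-fold connected sum of~$\P^2(\R)$. Let $\gamma$ be the automorphism that permutes the marked points cyclically, and let the $3$-manifold $\Theta$ be the mapping torus of~$\gamma$ on~$\overline M_{0,5}(\R)$.

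\begin{thm}\label{thmain}
Let $N$ be a manifold that admits a rational model, for example a point or a sphere. Then $\Theta\times N$ has continuum many pairwise nonisomorphic rational models~$X$ for which $\Da(X(\R))$ is trivial. In particular, there are such varieties in every dimension at least~$3$.
\end{thm}

\begin{thm}\label{thfinite}
Every finite group is isomorphic to $\Da(X(\R))$ for some smooth projective rational real variety~$X$.
\end{thm}

Uniqueness and transitivity also fail for very simple manifolds.

\begin{thm}\label{thproduct}
Let $N$ be a manifold of positive dimension that admits a rational model. Then each of $N\times S^2$ and $N\times S^1\times S^1$ has continuum many pairwise nonisomorphic rational models whose algebraic diffeomorphisms preserve every fiber of the projection onto~$N$.
\end{thm}

This applies to all tori of dimension at least~$3$, and to simply connected manifolds such as~$S^2\times S^2$. The models we construct are rational, but this cannot be seen without a real point of indeterminacy.

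\begin{thm}\label{thfano}
The varieties $X$ in the three theorems above can be chosen so that no birational map from~$X$ to a smooth Fano variety, such as a projective space or a quadric, is defined at all points of~$X(\R)$.
\end{thm}

Here is the idea of the proof. Our varieties are fibered in Del Pezzo surfaces of degree $5$ or~$6$ over a rational base. The generic fiber is rational, so there are many birational maps that destroy the fibration. We have to show that all of them have real base points. For surfaces, the Noether--Fano method was applied to maps without real base points by Ronga and Vust~\cite{RV}, and later in~\cite{KM,BM}. In our situation there are two steps.

The first step concerns base loci that dominate the base. In degree~$6$ they are removed by the links of Iskovskikh~\cite{Is}. In degree~$5$ they are controlled by a topological argument. Since the monodromy has order~$5$, a pair of conjugate base points is forced to cross a real conic of some fiber. If their multiplicity were large, that conic would lie in the base locus.

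The second step shows that the remaining base loci are harmless when the fibration is sufficiently twisted. This principle goes back to Sarkisov and Pukhlikov; see~\cite{Pu} for bases of higher dimension. We obtain it from the weak positivity theorem~\cite{Ca,Fu} and the delta invariants of the fibers. The use of basis type divisors together with positivity of direct images is inspired by Codogni and Patakfalvi~\cite{CP}.

Section~\ref{sefib} constructs the varieties. The two steps are carried out in Sections~\ref{selin} and~\ref{sepos}, and combined in Section~\ref{semaps}. The theorems are proved in Section~\ref{semain}. Section~\ref{sesums} treats connected sums and states what we could not decide.

\section{Del Pezzo fibrations attached to a polynomial}\label{sefib}

A \emph{conic class} on a Del Pezzo surface is the class of a fiber of a conic bundle structure over the algebraic closure. There are $r=5$ conic classes in degree~$5$, and $r=3$ in degree~$6$. When the Galois group permutes them transitively, they define an extension of degree~$r$ of the ground field, the \emph{field of conic classes}.

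The surface $\overline M_{0,5}$ is a Del Pezzo surface of degree~$5$ with automorphism group~$\Sym_5$. The closure~$F_6$ of the torus $x_1x_2x_3=1$ in~$(\P^1)^3$ is a Del Pezzo surface of degree~$6$. Its automorphism group is the semidirect product of that torus and $\Sym_3\times\{\pm1\}$, where $\Sym_3$ permutes the coordinates and $-1$ inverts them. It has two contractions onto~$\P^2$. They are exchanged by the transpositions, and also by~$-1$.

We fix a real surface~$F$ with an action of~$\Sym_r$, a smooth projective rational real variety~$B$ of positive dimension, and a finite group~$H$ of automorphisms of~$B$, in one of the following three ways.
\begin{description}
\item[Case 1.] $r=5$, $F=\overline M_{0,5}$ and $B=\P^1\times B'$ with $B'$ rational. The group $H$ acts on the factor~$B'$ only.
\item[Case 2.] $r=3$, $F=F_6$, and $H$ is trivial.
\item[Case 3.] $r=3$, $F$ is the real form of $F_6$ given by $x_i\mapsto1/\overline{x_i}$, and $H$ is trivial.
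\end{description}

Let $A$ be the pull-back to~$B$ of a very ample line bundle on~$B/H$, and let $w$ be the sum of the squares of a basis of its invariant sections. For a positive integer~$d$, put $L=\SO_{\P^1}(1)\otimes A^{2d}$ in Case~1, and $L=A^{2d}$ otherwise. Let $V_d$ be the real vector space of binary forms $p(y,z)$ of degree~$r$ whose coefficients are $H$-invariant sections of~$L$. Note that
\begin{itemize}
\item[$(*)$] an element of $V_d\otimes\C$ can be prescribed arbitrarily at any $2d+1$ complex points of~$B$ that lie in distinct $H$-orbits.
\end{itemize}
In the three cases, respectively, let $p_0\in V_d$ be the form
\[
w^d\im\bigl((y+iz)^5(t_0-it_1)\bigr),\qquad w^d\,y(y^2+z^2),\qquad w^d\,y(y^2-z^2),
\]
where $(t_0:t_1)$ are coordinates on the factor~$\P^1$ of~$B$.

For $p\in V_d$, let $R_p\subset B\times\P^1$ be the variety of roots of~$p$, and let $\Delta_p\in|(2r-2)L|$ be the divisor of its discriminant.

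\begin{lem}\label{legeneral}
Let $d$ be large. A general $p\in V_d$ has the following properties.
\begin{enumerate}
\item The variety $R_p$ is smooth with ample canonical class, the map $R_p\to B$ contracts no divisor, and $\Delta_p$ is reduced and is its branch divisor. The Galois group of~$p$ over~$\C(B)$ is~$\Sym_r$.
\item The automorphisms of $B$ that preserve~$\Delta_p$ are the elements of~$H$.
\item The set of $p'\in V_d$ such that $\Delta_{p'}$ is the image of~$\Delta_p$ by an automorphism of~$B$ is not Zariski dense in~$V_d$.
\end{enumerate}
\end{lem}

\begin{proof}
By $(*)$ and Bertini's Theorem, $R_p$ is smooth, $\Delta_p$ is reduced, and $p$ vanishes identically only over a subset of codimension at least~$r+1$ of~$B$. Being an ample divisor, $R_p$ is geometrically connected. Its canonical class is the restriction of $(K_B+L)\boxtimes\SO(r-2)$, which is ample for large~$d$. The Galois group is transitive of prime degree, and the monodromy around~$\Delta_p$ is a transposition. This proves~1.

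The complex automorphisms of~$B$ that fix the ample class $(2r-2)L$ form an algebraic group of dimension at most~$h^0(T_B)$. Put $j=h^0(T_B)+2$, and suppose that $d\geq j$. Let $\beta$ be an element of that group outside~$H$. Choose $b_1,\dots,b_j$ such that the $2j$ points $b_i,\beta(b_i)$ lie in distinct $H$-orbits. If $\beta$ preserves~$\Delta_p$, then the vectors $(\disc p(b_i))_i$ and $(\disc p(\beta b_i))_i$ are proportional, in suitable trivializations. By $(*)$ and the flatness of the function~$\disc$, this condition has codimension~$j-1$. As $j-1$ exceeds the dimension of the group, statement~2 follows. For~3, fix~$\beta$ and choose $j$ points $b_i\notin\beta(\Delta_p)$ in distinct orbits. The condition $\Delta_{p'}=\beta(\Delta_p)$ confines $(\disc p'(b_i))_i$ to a line, and we conclude in the same way.
\end{proof}

From now on, $d$ is so large that the lemma holds and that
\begin{equation}\label{eqample}
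K_B+\varepsilon L\ \text{ is ample, where }\varepsilon=1/432 .
\end{equation}
Moreover, $p$ is general and close to~$p_0$. Then $\Delta_p$ has no real points.

Put $B^\circ=B\setminus\Delta_p$. Let $P^\circ\to B^\circ$ be the $\Sym_r$-torsor of orderings of the roots of~$p$, and put $X_p^\circ=(P^\circ\times F)/\Sym_r$. This is a smooth family of Del Pezzo surfaces over~$B^\circ$. Extend it to a morphism
\[
\pi\colon X_p\longrightarrow B
\]
with $X_p$ smooth and projective. All real points of~$X_p$ lie in~$X_p^\circ$.

Let $X_\eta$ be the generic fiber of~$\pi$, a surface over $k=\R(B)$. Its field of conic classes is~$\R(R_p)$. Its Picard group is generated by the canonical class, since this is so for the $\Sym_r$-invariant part of~$\Pic(F_\C)$.

\begin{prop}\label{prmodel}
In the three cases, respectively, $X_p$ is a rational model of
\[
\Theta\times B'(\R),\qquad B(\R)\times S^2,\qquad B(\R)\times S^1\times S^1,
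\]
and $\pi$ induces the natural projection onto~$B(\R)$.
\end{prop}

\begin{proof}
A Del Pezzo surface of degree~$5$ is rational over its ground field~\cite{SD}. So is one of degree~$6$ with a rational point~\cite[Theorem~29.4]{Ma}, and in Cases 2 and~3 the point $(1,1,1)$ gives a rational point of~$X_\eta$. Hence $X_p$ is rational.

By Ehresmann's Theorem, the bundle $X_p(\R)\to B(\R)$ can be computed for~$p=p_0$. In Case~1, the roots over $(\cos\theta:\sin\theta)$ are the points $(\cos\varphi:\sin\varphi)$ with $5\varphi\equiv\theta$ modulo~$\pi\Z$. They are real, and one turn around~$\P^1(\R)$ permutes them cyclically. In the other cases the roots are constant. The real points of a fiber form the sphere $x_2=\overline{x_1}$ in Case~2, and the torus $|x_1|=|x_2|=1$ in Case~3.
\end{proof}

\section{Linear systems without real base points}\label{selin}

In this section, $\SM$ is a real linear system on~$X_p$ without fixed components that defines a birational map onto its image. We assume that \emph{$\SM$ has no real base points}. Its restriction $\SM_\eta$ to~$X_\eta$ is contained in~$|-\nu K|$ for some integer~$\nu>0$.

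A field is \emph{nonreal} if it has no ordering, and a closed point is nonreal if its residue field is. By the Artin--Lang Theorem, all base points of~$\SM_\eta$ are nonreal. A nonreal finite extension of~$k$ has even degree.

We begin with Case~1. The five conic bundles $c_i\colon\overline M_{0,5}\to\P^1$ are given by the cross-ratios
\[
c_i=\frac{(z_i-z_{i+3})(z_{i+1}-z_{i+2})}{(z_i-z_{i+2})(z_{i+1}-z_{i+3})},\qquad i\in\Z/5 .
\]
Every irreducible component of a real fiber of~$c_i$ has real points. One has $c_i\circ\gamma=c_{i+1}$, and a direct computation gives the classical pentagon relation
\[
c_{i-1}c_{i+1}=1-c_i .
\]

\begin{lem}\label{lepentagon}
Let $j$ be an integer prime to~$5$, and let $q$ be a path in $\overline M_{0,5}(\C)$ from a point $x$ to~$\gamma^j(x)$. Then $q$ meets a real fiber of some~$c_i$.
\end{lem}

\begin{proof}
Suppose not. Then each $c_i$ is finite along~$q$, and $\im c_i$ has a constant sign~$s_i$. Comparing the endpoints gives $s_{i+j}=s_i$, so all the signs are equal. Conjugating if necessary, we may assume that they are positive. Let $\theta_i\in(0,\pi)$ be the argument of~$c_i(x)$. The argument of $c_i(x)-1$ lies in~$(\theta_i,\pi)$. Therefore, the pentagon relation gives
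\[
\theta_{i-1}+\theta_{i+1}>\pi+\theta_i .
\]
Summing over~$i$, we get $\sum\theta_i>5\pi$, which is impossible.
\end{proof}

\begin{prop}\label{prfive}
In Case~1, the multiplicity of~$\SM_\eta$ at every point is at most~$\nu$.
\end{prop}

\begin{proof}
Suppose that a closed point of degree~$e$ has multiplicity $\mu>\nu$. Then $e\mu^2\leq5\nu^2$, so $e\leq4$. Let $Z\subset X_p$ be its closure. It has no real points, and every member of~$\SM$ has multiplicity at least~$\mu$ at every point of~$Z(\C)$.

Let $\ell=\P^1\times\{b'\}$ for a general real point~$b'$ of~$B'$. Then $Z_\C$ contains an irreducible curve that is a branched cover of~$\ell_\C$ of degree at most~$4$. Fix a point of the circle~$\ell(\R)$. For each point of the curve above it, choose a lift of the circle that starts there. Taking endpoints defines a self-map of a set with at most four elements. It has a periodic point, so $Z(\C)$ contains a loop that covers~$\ell(\R)$ exactly $j$ times, where $1\leq j\leq4$.

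Over the universal cover of~$\ell(\R)$, the fibration is the product with~$\overline M_{0,5}$, compatibly with complex conjugation. Our loop becomes a path from a point~$x$ to~$\gamma^{\pm j}(x)$. By Lemma~\ref{lepentagon}, some real fiber of~$\pi$ contains a real fiber~$C$ of some~$c_i$ that passes through a point~$q$ of~$Z(\C)$. Then $C$ also passes through~$\overline q\in Z(\C)$, and $\overline q\neq q$.

Each component of~$C$ has real points, so a general member~$M$ of~$\SM$ contains none of them. It follows that $2\nu=M\cdot C\geq2\mu$, a contradiction.
\end{proof}

In Cases 2 and~3 we have to change the generic fiber. The links used below are those of~\cite{Is}; their effect on the Galois action is studied in detail in~\cite{KY}.

\begin{prop}\label{prsix}
In Cases 2 and~3, there is a birational map over~$k$ from~$X_\eta$ to a Del Pezzo surface~$F'$ of degree~$6$ with the same field of conic classes, such that the transform of~$\SM_\eta$ lies in~$|-\nu'K_{F'}|$ for some~$\nu'$, and has only nonreal base points, of multiplicity at most~$\nu'$.
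\end{prop}

\begin{proof}
Consider the pairs $(S,\SM_S)$ such that
\begin{itemize}
\item $S$ is a Del Pezzo surface of degree~$6$ over~$k$ with $\Pic(S)=\Z K_S$,
\item the quadratic extension of~$k$ defined by the two contractions of~$S$ onto~$\P^2$ is nonreal, and
\item $\SM_S\subset|-\nu K_S|$ is a linear system without fixed components whose base points are nonreal.
\end{itemize}
The pair $(X_\eta,\SM_\eta)$ is one of them. Indeed, over every real point of~$B$, complex conjugation exchanges the two contractions.

Suppose that $\SM_S$ has multiplicity $\mu>\nu$ at a closed point~$x$. The degree of~$x$ is even and less than~$6$. Let $Y$ be the blow-up of~$x$, with exceptional divisor~$E$. It has Picard number~$2$, and $-K_Y$ lies strictly between the nef classes $-K_S$ and~$-\nu K_S-\mu E$. Hence $Y$ is a Del Pezzo surface.

If $x$ has degree~$4$, let $E'\sim-4K_Y-E$ be the image of~$E$ by the Geiser involution. Its contraction is a surface $S'\cong S$, and $\nu$ is replaced by~$5\nu-4\mu$.

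If $x$ has degree~$2$, let $E'\sim-K_Y-E$ be the sum of the strict transforms of the lines through~$x$ for the two contractions onto~$\P^2$. These are disjoint $(-1)$-curves. Contracting them gives a Del Pezzo surface~$S'$ of degree~$6$ and Picard number~$1$, and $\nu$ is replaced by~$2\nu-\mu$. The geometric components of~$E$ become curves of self-intersection~$1$ that define the two contractions of~$S'$ onto~$\P^2$. So the quadratic extension of~$S'$ is the residue field of~$x$, which is nonreal. The Galois module $\Pic(Y_{\overline k})\otimes\Q$ has a single irreducible summand of dimension~$2$. It determines the field of conic classes of both $S$ and~$S'$, so these fields are isomorphic.

In both cases $E'$ is contracted to a nonreal point. Every other base point on~$S'$ lies over a base point on~$S$, and is nonreal too. We have thus obtained a pair of the same kind with a smaller~$\nu$, and we conclude by induction.
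\end{proof}

To treat all cases at once, put $F'=X_\eta$ in Case~1. From now on we write $\SM'\subset|-\nu K_{F'}|$ for the transform of~$\SM$ on~$F'$.

\begin{cor}\label{colc}
The pair $(F',\frac1\nu\SM')$ is canonical, and the pair $(F',\frac9{8\nu}\SM')$ is log canonical.
\end{cor}

\begin{proof}
All multiplicities are at most~$\nu$, hence so are those at infinitely near points. This gives the first statement. A geometric base point has at least one other conjugate, so two general members of~$\SM'$ have local intersection number at most~$3\nu^2$ there. The log canonical threshold~$c$ and the multiplicity~$e$ of an ideal of finite colength at a smooth point of a surface satisfy $c^2e\geq4$~\cite{dFEM}. Therefore, $c\geq2/(\sqrt3\,\nu)>9/(8\nu)$.
\end{proof}

\section{Positivity of the adjoint divisor}\label{sepos}

In this section we work over~$\C$, and $k$ stands for~$\C(B)$. We use two known results.

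The first is the weak positivity theorem~\cite[Theorem~4.13]{Ca}, \cite[Theorem~1.1]{Fu}. Let $\pi\colon W\to B$ be a surjective morphism of smooth projective varieties, let $(W,\Delta)$ be log canonical, and let $m(K_W+\Delta)$ be integral, with $m>0$. Then $\pi_*\SO(m(K_{W/B}+\Delta))$ is weakly positive. In particular, its determinant is pseudoeffective.

The second concerns \emph{basis type divisors} of level~$l$ on~$F$, in the sense of Fujita and Odaka~\cite{FO}. These are the divisors $\frac1{lh}\sum_j\mathrm{div}(s_j)$, where $s_1,\dots,s_h$ is a basis of~$H^0(F,-lK_F)$. In degree~$5$, the local delta invariant is at least $15/13$ at every point. In degree~$6$, it is $6/5$ on the open torus and $1$ elsewhere~\cite{Ak}. By the uniform estimate of Blum and Jonsson~\cite[Corollary~3.6]{BJ}, there are numbers $\lambda_l\geq1$ tending to~$1$ such that every basis type divisor~$D_l$ of large level~$l$ satisfies:
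\begin{itemize}
\item[(a)] $(F,D_l/\lambda_l)$ is log canonical;
\item[(b)] $(F,\frac87D_l)$ is log canonical everywhere in degree~$5$, and on the open torus in degree~$6$.
\end{itemize}

\begin{prop}\label{prpos}
Let $W$ be a smooth projective variety with a birational morphism to~$X_p$, whose generic fiber over~$B$ dominates~$F'$. Suppose that the transform of~$\SM$ on~$W$ is base point free, and let $M$ be its class. Then
\[
K_W+\tfrac1\nu M-\pi^*(K_B+\varepsilon L)
\]
is pseudoeffective.
\end{prop}

\begin{proof}
\emph{Step 1: a divisor on the base.}
By flattening~\cite[Lemma~7.3]{Vi}, there are smooth projective modifications $B_1\to B$ and $W_1\to W$, with a morphism $\pi\colon W_1\to B_1$, such that every divisor of~$W_1$ whose image in~$B_1$ has codimension at least~$2$ is exceptional over~$W$. Let $\Gamma$ be the reduced sum of the divisors of~$W_1$ that dominate~$B_1$ and are exceptional over~$F'$. We may assume that $\Gamma$ has simple normal crossings. Write $K_{\mathrm{rel}}=K_{W_1/B_1}$.

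Since $\SM'\subset|-\nu K_{F'}|$, the line bundle $\nu K_{\mathrm{rel}}+M$ has a rational section~$\sigma$ whose divisor on the generic fiber is supported on~$\Gamma$. That divisor is effective, because $(F',\frac1\nu\SM')$ is canonical. For a prime divisor~$P$ of~$B_1$, put
\[
b_P=\min_E\frac{\ord_E\sigma}{\nu\,\ord_E\pi^*P},
\]
where $E$ runs over the prime divisors of~$W_1$ with image~$P$. Put $D=\sum b_PP$. Then
\begin{equation}\label{eqD}
K_{\mathrm{rel}}+\tfrac1\nu M-\pi^*D
\end{equation}
is $\Q$-linearly equivalent to an effective divisor, up to divisors exceptional over~$W$. Let $Q$ be the sum of the prime divisors of~$B_1$ at which the extension $\C(R_p)/k$ ramifies. In Steps 2 to~4 we prove that
\begin{equation}\label{eqclaim}
9D-\tfrac1{48}Q\quad\text{is pseudoeffective.}
\end{equation}

\emph{Step 2: a weakly positive sheaf.}
Let $l$ be a large multiple of~$\nu$, and put
\[
\SE=\pi_*\SO\bigl(8l(K_{\mathrm{rel}}+\Gamma)+\tfrac{9l}\nu M\bigr).
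\]
As $M$ is base point free, the weak positivity theorem applies, and $\det\SE$ is pseudoeffective. The map $s\mapsto\sigma^{9l/\nu}s$ identifies $H^0(F',-lK_{F'})$ with the generic stalk of~$\SE$. Indeed, along a component of~$\Gamma$ with discrepancy~$\alpha$ over~$F'$, at which $\SM'$ has multiplicity~$\mu$, the order of $\sigma^{9l/\nu}s$ is at least
\[
9l\Bigl(\alpha-\frac\mu\nu\Bigr)-l\alpha+8l=8l\Bigl(\alpha+1-\frac{9\mu}{8\nu}\Bigr),
\]
and this is nonnegative by Corollary~\ref{colc}.

The surface $F'$ is the twist of~$F$ by a Galois extension $\tilde k/k$ whose group~$G$ is a subgroup of $\Sym_5$, or of $\Sym_3\times\{\pm1\}$. In degree~$6$ this holds because $F'$ is rational, and so has a $k$-point outside its lines. The field $\tilde k$ contains~$\C(R_p)$. Put $V=H^0(F,-lK_F)$ and $h=\dim V$. The group $G$ acts on~$\det V$ by~$\pm1$. Hence a generator~$\xi$ of~$(\det V)^{\otimes2}$ defines a rational section of~$(\det\SE)^{\otimes2}$. In degree~$6$, the torus acts trivially on~$\det V$, since its character is invariant under~$-1$. We may therefore compose the isomorphism $F'_{\tilde k}\cong F_{\tilde k}$ with a translation without changing~$\xi$.

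\emph{Step 3: the order of $\xi$ along a prime divisor $P$.}
Let $E$ be a divisor that computes~$b_P$, and let $e=\ord_E\pi^*P$. Extend $\ord_E/e$ to a valuation~$v$ of the field~$\tilde k(F)$. Then $v=\ord_{\tilde E}/(me)$, where $\tilde E$ is a divisor over~$E$ with ramification index~$m$. Let $\SO\subset\tilde k$ be the valuation ring of~$v$, with uniformizer~$\tau$ and ramification index~$\rho$ over~$P$. Let $F_0$ be the special fiber of~$F_\SO$. Denote by~$a$ the log discrepancy of~$\tilde E$ for the pair $(F_\SO,F_0)$, divided by~$me$. Then $a\geq0$, with equality only if~$\tilde E=F_0$.

Let $\omega$ be a local generator of~$K_F$ at the center of~$v$, and let $\omega_E$ be a local generator of~$K_{\mathrm{rel}}$ along~$E$. We claim that
\begin{equation}\label{eqomega}
v(\omega/\omega_E)=a+1-1/e .
\end{equation}
To see this, let $t$ and $t_E$ be local equations of $P$ and~$E$, and let $\varpi$ be a local generator of~$K_{B_1}$ along~$P$. A form of top degree with a simple pole along a divisor keeps a simple pole under finite extensions. Hence $\omega\wedge\varpi/t$ generates the log canonical bundle of $(F_\SO,F_0)$, and $\omega_E\wedge\varpi/t_E$ has a simple pole along~$\tilde E$. The value of~$v$ on their ratio is therefore~$a$. Since $v(t)=1$ and $v(t_E)=1/e$, the claim follows.

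By the theory of elementary divisors, there are a basis $s_1,\dots,s_h$ of~$V\otimes\SO$ and integers~$n_j$ such that the $\tau^{n_j}s_j$ form a basis of~$\SE_P\otimes\SO$. Then $\ord_P\xi=-2\sum n_j/\rho$. Write $s_j=u_j\omega^{-l}$. Sections of~$\SE_P$ are regular along~$E$, so
\[
9lb_P+n_j/\rho+v(u_j)-l\,v(\omega/\omega_E)\geq0 .
\]
Summing over~$j$ and using~\eqref{eqomega}, we get
\begin{equation}\label{eqorder}
\frac{\ord_P\xi}{2lh}\leq9b_P+u-a-\Bigl(1-\frac1e\Bigr),\qquad\text{where }u=\frac1{lh}\sum_jv(u_j).
\end{equation}
The sections $s_j$ restrict to a basis of~$V$ on the general fiber of~$F_0$ over its base. By inversion of adjunction~\cite[Theorem~7.5]{Ko}, statement~(a) gives $u\leq\lambda_la$. In the same way, (b) gives $u\leq\frac78a$, provided in degree~$6$ that the center of~$v$ meets the open torus.

\emph{Step 4: the gain along $Q$.}
Let $P$ be a component of~$Q$, so that $\rho>1$. If $e\geq2$, the last term of~\eqref{eqorder} is at most~$-1/2$.

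Suppose that $e=1$. The inertia group $I\subset G$ of~$\tilde E$ is cyclic of order~$m$, so $m\leq6$. It is contained in the inertia group of~$\SO$, so $m\leq\rho$. The value group $\frac1m\Z$ of~$v$ contains the value group $\frac1\rho\Z$ of~$\tilde k$. Hence $m=\rho$ and the two value groups are equal. In degree~$6$ we can thus arrange, by a translation defined over~$\tilde k$, that $v(x_i)=0$ for all~$i$. Then the center of~$v$ meets the open torus. So $u\leq\frac78a$ in both degrees.

The group $I$ is nontrivial, and it acts trivially on the function field of~$\tilde E$. This rules out $\tilde E=F_0$. Indeed, in degree~$5$ the group~$I$ acts faithfully on the subfield $\C(F)$ of the function field of~$F_0$. In degree~$6$, a nontrivial element of~$I$ takes some character of the torus to a $\tilde k$-multiple of a different character. It follows that $a\geq1/m\geq1/6$, and $u-a\leq-1/48$.

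The numbers $a=a_P$ do not depend on~$l$, and almost all of them vanish. We have shown that
\[
\frac{\mathrm{div}(\xi)}{2lh}\leq9D-\frac1{48}Q+(\lambda_l-1)\sum_Pa_PP .
\]
The left-hand side is pseudoeffective. Letting $l$ tend to infinity gives~\eqref{eqclaim}.

\emph{Step 5: conclusion.}
Put $Z=K_{B_1}-K_B$, an effective divisor. Let $R_1$ be a smooth modification of~$R_p$ with a morphism $q\colon R_1\to B_1$. By the formula for the canonical class of~$R_p$, the class $K_{R_1}-q^*(K_B+L)$ is effective. The push-forward of the ramification divisor of~$q$ is at most~$rQ$. Hence $Q+Z-L$ is pseudoeffective. By~\eqref{eqclaim}, so is
\[
Z+D-\varepsilon L=(D-\varepsilon Q)+\varepsilon(Q+Z-L)+(1-\varepsilon)Z .
\]
Add its pull-back to~\eqref{eqD}, and push the sum forward to~$W$.
\end{proof}

\section{Birational maps defined at all real points}\label{semaps}

\begin{thm}\label{thrigid}
Let $Y$ be a smooth projective real variety, and let $g\colon Y\to T$ be a morphism onto a projective variety. Suppose that $g$ is smooth, with Fano fibers of positive dimension, over a dense Zariski open subset $U$ of~$T$ containing~$g(Y(\R))$. Let $f\colon X_p\dasharrow Y$ be a birational map defined at all real points. Then there is a birational map $\beta\colon B\dasharrow T$ with $g\circ f=\beta\circ\pi$.

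If the generic fibers of $g$ and~$\pi$ have the same degree, then they have the same field of conic classes. In Case~1, $f$ is then an isomorphism between them.
\end{thm}

\begin{proof}
Choose $m>0$ and a very ample divisor~$A_T$ on~$T$ such that the linear system $|-mK_Y+g^*A_T|$ embeds~$g^{-1}(U)$. Let $W\to Y$ be a smooth modification on which its moving part~$M$ is base point free. The class $mK_W+M$ is effective on the generic fiber of~$g$. Adding to~$M$ a large multiple of~$g^*A_T$, we may assume that
\begin{equation}\label{eqeff}
mK_W+M-g^*A_T\quad\text{is effective.}
\end{equation}
This remains true on higher models.

Let $\SM$ be the transform of~$|M|$ on~$X_p$. The map it defines is regular at all real points, so $\SM$ has no real base points. Let $F'$ and~$\nu$ be as in Corollary~\ref{colc}. After further blow-ups, Proposition~\ref{prpos} applies to~$W$.

Spread $F'$ out over an open subset of~$B$, and let $C'$ be a general hyperplane section of a general fiber. Let $C$ be a general curve section of a general fiber of~$g$. These curves avoid the loci that are blown up in~$W$, and they move in families covering~$W$. Therefore,
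\[
M\cdot C'=-\nu K_W\cdot C'>0,\qquad M\cdot C=-mK_W\cdot C>0 .
\]
Intersect~\eqref{eqeff} with~$C'$, and the divisor of Proposition~\ref{prpos} with~$C$. This gives
\[
\Bigl(1-\frac m\nu\Bigr)M\cdot C'\geq g^*A_T\cdot C',\qquad
\Bigl(\frac1\nu-\frac1m\Bigr)M\cdot C\geq\pi^*(K_B+\varepsilon L)\cdot C .
\]
Both right-hand sides are nonnegative, by~\eqref{eqample}. Hence $\nu=m$, the curve $C'$ is contracted by~$g$, and $C$ is contracted by~$\pi$. Such curves connect general pairs of points in the respective fibers. So $f$ identifies the two fibrations birationally, which gives~$\beta$.

On the generic fibers, $\SM'\subset|-mK_{F'}|$ corresponds to a base point free subsystem of~$|-mK_{Y_\eta}|$ that embeds~$Y_\eta$. If the degrees are equal, the two systems have the same self-intersection, so $\SM'$ has no base points. Then $F'\to Y_\eta$ is a birational morphism between smooth surfaces with the same~$K^2$, hence an isomorphism.
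\end{proof}

\begin{cor}\label{coiso}
Let $p,p'\in V_d$ be general and close to~$p_0$. An algebraic diffeomorphism $f\colon X_p(\R)\to X_{p'}(\R)$ lies over an automorphism~$\beta$ of~$B$ such that $\beta(\Delta_p)=\Delta_{p'}$. In Case~1, $f$ is determined by~$\beta$.
\end{cor}

\begin{proof}
Theorem~\ref{thrigid} gives a birational self-map~$\beta$ of~$B$, and a birational map $R_p\dasharrow R_{p'}$ over it. The latter is an isomorphism, since both varieties are smooth with ample canonical class. Their projections to~$B$ contract no divisor. Hence $\beta$ is an isomorphism in codimension~$1$ that takes the branch divisor $\Delta_p$ to~$\Delta_{p'}$. These divisors are ample, so $\beta$ is an automorphism.

In Case~1, two maps over the same~$\beta$ differ by an automorphism of~$X_\eta$. This is an element of~$\Sym_5$ that commutes with the Galois group~$\Sym_5$, so it is trivial.
\end{proof}

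\section{Proofs of the main theorems}\label{semain}

In each of the three cases, the forms~$p$ we have considered fill a nonempty open subset of~$V_d$. By Corollary~\ref{coiso} and Lemma~\ref{legeneral}.3, those that give models isomorphic to a fixed one lie in a proper algebraic subset. Choose an analytic arc in our open subset that lies in no proper algebraic subset of~$V_d$. It meets each such subset in a countable set. Therefore, the varieties $X_p$ fall into continuum many isomorphism classes of models.

In Case~1, the group $H$ acts on~$X_p^\circ$, because $p$ is invariant. By Corollary~\ref{coiso} and Lemma~\ref{legeneral}.2, there are no other algebraic diffeomorphisms:
\[
\Da(X_p(\R))=H .
\]
Take for $B'$ a rational model of~$N$, and for $H$ the trivial group. With Proposition~\ref{prmodel}, this proves Theorem~\ref{thmain}. Any finite group acts faithfully on some projective space~$B'$ by permuting the coordinates. This proves Theorem~\ref{thfinite}.

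In Cases 2 and~3, take for~$B$ a rational model of~$N$. By the same two statements, every algebraic diffeomorphism of~$X_p(\R)$ lies over the identity of~$B$. This proves Theorem~\ref{thproduct}.

Finally, Theorem~\ref{thfano} follows from Theorem~\ref{thrigid} with $T$ a point, since $B$ has positive dimension.\qed

\section{Connected sums}\label{sesums}

For surfaces, blowing up can erase the difference between two varieties: the torus and the Klein bottle have isomorphic blow-ups at one real point. The models of Theorem~\ref{thproduct} remain distinct after any number of such blow-ups.

\begin{cor}
Let $N$ be a manifold of dimension $n-2\geq1$ that admits a rational model. Then the connected sum of $N\times S^2$, or of $N\times S^1\times S^1$, with any number of copies of~$\P^n(\R)$ has continuum many pairwise nonisomorphic rational models.
\end{cor}

\begin{proof}
In Cases 2 and~3, the absence of real base points was used only to ensure that the base points of~$\SM_\eta$ are nonreal. This still holds if $\SM$ has finitely many real base points, by the Artin--Lang Theorem. An algebraic diffeomorphism between blow-ups of $X_p$ and~$X_{p'}$ at real points gives a birational map $X_p\dasharrow X_{p'}$ defined at all but finitely many real points. Hence the proof of Corollary~\ref{coiso} applies to it, and we conclude as in Section~\ref{semain}.
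\end{proof}

All our models carry a fibration that is defined at every real point and has a rational section. The method therefore says nothing about the two simplest $3$-manifolds, and we were unable to answer the following.

\begin{qu}
Do $S^3$ and $\P^3(\R)$ each have exactly one rational model, up to isomorphism?
\end{qu}

\begin{thebibliography}{99}\small

\bibitem{Ak} H.~Akaike, \emph{Local delta invariants of weak del Pezzo surfaces with the anti-canonical degree $\geq5$}, arXiv:2304.09437.

\bibitem{BH} I.~Biswas, J.~Huisman, \emph{Rational real algebraic models of topological surfaces}, Doc. Math. 12 (2007).

\bibitem{BM} J.~Blanc, F.~Mangolte, \emph{Geometrically rational real conic bundles and very transitive actions}, Compos. Math. 147 (2011).

\bibitem{BJ} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem{Ca} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

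\bibitem{CP} G.~Codogni, Zs.~Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. 223 (2021).

\bibitem{dFEM} T.~de Fernex, L.~Ein, M.~Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).

\bibitem{Fu} O.~Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. 75 (2017); arXiv:1406.1834.

\bibitem{FO} K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem{HM} J.~Huisman, F.~Mangolte, \emph{The group of automorphisms of a real rational surface is $n$-transitive}, Bull. Lond. Math. Soc. 41 (2009).

\bibitem{Is} V.~A.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).

\bibitem{Ko} J.~Koll\'ar, \emph{Singularities of pairs}, in: Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part~1 (1997).

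\bibitem{KM} J.~Koll\'ar, F.~Mangolte, \emph{Cremona transformations and diffeomorphisms of surfaces}, Adv. Math. 222 (2009).

\bibitem{KY} E.~Kurz, E.~Yasinsky, \emph{Birational geometry of sextic del Pezzo surfaces}, arXiv:2507.21737.

\bibitem{Ma} Yu.~I.~Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem{Pu} A.~V.~Pukhlikov, \emph{Birationally rigid Fano fibre spaces. II}, Izv. Math. 79 (2015).

\bibitem{RV} F.~Ronga, T.~Vust, \emph{Diffeomorfismi birazionali del piano proiettivo reale}, Comment. Math. Helv. 80 (2005).

\bibitem{SD} H.~P.~F.~Swinnerton-Dyer, \emph{Rational points on del Pezzo surfaces of degree~$5$}, in: Algebraic Geometry, Oslo 1970, Wolters-Noordhoff, 1972.

\bibitem{Vi} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

\end{thebibliography}
\end{document}
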